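\documentclass[12pt,a4paper]{amsart}

\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\hg}{\widehat{\gamma}}
\newcommand{\defn}[1]{\textbf{#1}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\CL}{CL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Cohen-Lenstra heuristics for random walks]{The Cohen-Lenstra heuristics at all primes for random walks on linear groups}
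\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\gamma_n$ be a random walk on a group of integer matrices whose Zariski closure is connected and perfect. We prove a geometric sieve for $\gamma_n$: if some polynomials cut out a subvariety of codimension at least two, then the greatest common divisor of their values at $\gamma_n$ has the limit law predicted by Haar measure. Cokernels built from $\gamma_n$ are therefore universal at all primes simultaneously. In particular, the $3$-manifold $M_n$ given by a random Heegaard splitting of genus $g$ and length $n$ satisfies
\[
  \PP\bigl(H_1(M_n;\Z) \text{ is cyclic}\bigr) = \frac{\zeta(2)\zeta(4)\cdots\zeta(2g)}{\zeta(2)\zeta(3)\cdots\zeta(g+1)} + O(e^{-cn}).
\]
\end{abstract}

\maketitle

\section{Introduction}

For $u \geq 1$, Cohen and Lenstra \cite{CL} introduced the probability measure
\[
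  \CL_u(B) := \frac{1}{\abs{B}^u \abs{\Aut B}} \prod_{k=u+1}^\infty \zeta(k)^{-1}
\]
on isomorphism classes of finite abelian groups, as a model for class groups of number fields of unit rank $u$. For $u = 0$ the weights are not summable. They still give a distribution for each Sylow subgroup, and they predict a cyclic group with probability
\[
  \kappa := \prod_p \Bigl(1 + \frac{1}{p^2-p}\Bigr) \prod_{k=2}^\infty \zeta(k)^{-1} = 0.8469\ldots.
\]

Friedman and Washington \cite{FW} found these distributions in the cokernels of Haar random $p$-adic matrices. Maples \cite{Map} argued that they should be insensitive to the way the group is produced, and treated matrices with iid entries at finitely many primes; see also Wood \cite{Wood}. To decide whether a cokernel is trivial or cyclic one needs \emph{all} primes, including those far beyond the range in which the matrix is equidistributed. Nguyen and Wood achieved this for iid matrices \cite{NW1}, and then for symmetric matrices and Laplacians of dense random graphs \cite{NW2}. Their arguments need the last few rows or columns to consist of fresh independent entries. For other constructions, such as those in \cite{DT,Gor,Mes,Raj,SW}, the results concern finitely many primes at a time. In this article we obtain universality at all primes for products of random matrices, where no independent entries are available.

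Let $\nu$ be a probability measure on $\SL_N(\Z)$ with finite support $\Sigma$. Let $\Gamma$ be the group generated by $\Sigma$ and let $G$ be its Zariski closure. We call $\nu$ \defn{admissible} if
\begin{enumerate}
\item $G$ is non-trivial, connected, and equal to its commutator subgroup, and
\item for some $k \geq 1$ the elements $\alpha^{-1}\beta$ with $\alpha,\beta \in \Sigma^k$ generate $\Gamma$.
\end{enumerate}
The second condition rules out periodicity, and it holds whenever $1 \in \Sigma$. The group $\Gamma$ may have infinite index in $G(\Z)$. We let $\gamma_n$ be the product of $n$ independent samples from $\nu$, and we let $\hg$ be a Haar random element of the closure $\widehat{\Gamma}$ of $\Gamma$ in $\prod_p \SL_N(\Z_p)$.

We say that $\Gamma$ \defn{expands} if its Cayley graphs modulo $q$, for all $q \geq 1$, form an expander family. By property (T) this holds for $\SL_N(\Z)$ with $N \geq 3$ and for $\Sp_{2g}(\Z)$ with $g \geq 2$. It also holds for every finitely generated Zariski-dense subgroup of $\SL_N(\Z)$ \cite{BV}.

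The cokernel of a square matrix typically has one huge cyclic factor, which has to be set aside before a limit can exist. If $A$ is an integer matrix with $a$ rows, write $\coker A \cong \bigoplus_{i=1}^a \Z/m_i\Z$ with $m_1 \mid m_2 \mid \cdots \mid m_a$, and put
\[
  \coker_j A := \bigoplus_{i=1}^{a-j} \Z/m_i\Z.
\]
Thus $\coker_0 A = \coker A$, and $\coker_j A = 0$ exactly when $\coker A$ is generated by $j$ elements. For a matrix over $\prod_p \Z_p$ we make the same definition one prime at a time. Let $R$ be the ring of integer polynomials in the entries of an $N \times N$ matrix $x$. Our first result says that the limit law depends on $\nu$ only through $\widehat{\Gamma}$.

\begin{theorem} \label{thm:cokernel}
Let $\nu$ be admissible, let $A$ be a matrix over $R$ with $a$ rows, and let $0 \leq j < a$. Suppose that $\{x \in G \mid \rank A(x) < a-j\}$ has codimension at least two in $G$. Then $\coker_j A(\hg)$ is almost surely finite, and
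\[
  \dtv\bigl(\coker_j A(\gamma_n),\, \coker_j A(\hg)\bigr) \longrightarrow 0
\]
as $n \to \infty$. If $\Gamma$ expands, this total variation distance is $O(e^{-cn})$ for some $c > 0$.
\end{theorem}

Behind this lies a general sieve. Given $f_1, \dotsc, f_r \in R$, we write $q \mid \Delta(\gamma)$ if every $f_i(\gamma)$ vanishes modulo $q$, and we let $\Delta(\gamma)$ be the supremum of such $q$. For an integer matrix $\gamma$ this is $\gcd(f_1(\gamma), \dotsc, f_r(\gamma))$, or $\infty$ if all the values are zero.

\begin{theorem} \label{thm:sieve}
Let $\nu$ be admissible, and suppose that $Z := \{x \in G \mid f_1(x) = \cdots = f_r(x) = 0\}$ has codimension at least two in $G$. Then there is $c > 0$ such that
\[
  \PP(\Delta(\gamma_n) > T) = O(T^{-c} + e^{-cn})
\]
for all $T, n \geq 1$. Moreover $\Delta(\gamma_n)$ converges to $\Delta(\hg)$ in total variation, and the distance is $O(e^{-cn})$ if $\Gamma$ expands.
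\end{theorem}

The first application is to the random $3$-manifolds of Dunfield and Thurston \cite{DT}. Fix a finitely supported probability measure on the mapping class group of genus $g$, whose support generates the group and contains the identity. Let $M_n$ be obtained by gluing two handlebodies along the product of $n$ independent samples.

\begin{corollary} \label{cor:manifolds}
For every $g \geq 2$,
\[
  \PP\bigl(H_1(M_n;\Z) \text{ is cyclic}\bigr) = \frac{\zeta(2)\zeta(4)\cdots\zeta(2g)}{\zeta(2)\zeta(3)\cdots\zeta(g+1)} + O(e^{-cn}).
\]
Moreover $H_1(M_n;\Z)$ is the direct sum of a cyclic group and a group whose law converges exponentially fast, in total variation, to a law on finite abelian groups depending only on $g$.
\end{corollary}

In genus two the limit is $\zeta(4)/\zeta(3) = 0.9003\ldots$. As $g \to \infty$ it tends to $\prod_{k \geq 1} \zeta(2k+1)^{-1} = 0.7935\ldots$, the constant found in \cite{NW2} for sandpile groups. Without the symplectic symmetry we get the original measures of Cohen and Lenstra.

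\begin{corollary} \label{cor:submatrix}
Let $\nu$ be admissible with $\Gamma = \SL_N(\Z)$. Let $A_n$ be the $a \times (a+u)$ submatrix of $\gamma_n$ in a fixed position, where $2 \leq a < N$ and $a + u \leq N$. If $u \geq 1$, then for all finite abelian groups $B$,
\[
  \PP(\coker A_n \cong B) = \CL_u(B) + O(2^{-a} + 2^{a-N}) + O_\nu(e^{-cn}),
\]
where the first implied constant is absolute. If $u = 0$, then $\coker A_n$ is cyclic with probability $\kappa$, up to the same errors.
\end{corollary}

This covers some matrices with independent entries, of which only a bounded number in each row are random.

\begin{corollary} \label{cor:band}
Let $\xi$ be a finitely supported random integer which is not constant modulo any prime, and let $m \geq u+2$. Form the block tridiagonal matrix with $n$ diagonal blocks of size $m \times m$, whose entries are independent copies of $\xi$, and with all adjacent blocks equal to $-I$. Let $A_n$ be this matrix with its first $u$ rows deleted. Then the conclusions of Corollary~\ref{cor:submatrix} hold with error $O(2^{u-m}) + O_{\xi,m}(e^{-cn})$.
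\end{corollary}

For integer points in a box, the analogue of Theorem~\ref{thm:sieve} is the geometric sieve of Ekedahl \cite{Eke}, developed by Poonen \cite{Poo} and Bhargava \cite{Bha}. Browning and Heath-Brown \cite{BHB} extended it to quadrics. Cao and Huang \cite{CH} used fibrations by subgroups to find integral points avoiding a codimension two subset in isotropic groups and spin groups. For thin groups, the affine sieve of Bourgain, Gamburd and Sarnak \cite{BGS} reaches primes up to a small power of the height, and says nothing about the larger ones. Likewise, the homology of $M_n$ was determined at each finite set of primes in \cite{DT}, and primes up to $e^{cn}$ were sieved by Kowalski \cite[Chapter 7]{Kow}. Sawin and Wood \cite{SW} found the large genus law of the profinite completion of $\pi_1(M_n)$, in a topology that sees finitely many quotients at a time. To our knowledge it was not known that $H_1(M_n;\Z)$ is cyclic with probability bounded away from zero.

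The shape of these estimates cannot be improved. If $1 \in \Sigma$ and $1 \in Z$, then $\Delta(\gamma_n) = \infty$ with probability at least $\nu(1)^n$, so an exponential error term is needed. Codimension two is also needed, since by Lemma~\ref{lem:bounded} below a single non-constant function on $G$ tends to infinity in probability along the walk.

Here is the idea of the proof. Expansion controls the primes up to $e^{\eta n}$ for a small $\eta$, while the values $f_i(\gamma_n)$ can be as large as $e^{Cn}$. Ekedahl handles large primes by eliminating a variable: a resultant gives one integer, independent of the last coordinate, which all the relevant primes divide. A random walk has no last coordinate, and we replace elimination by interpolation. Cut the walk in half, $\gamma_n = v\xi$, and sample the second half $K$ times. The translates $Z\xi_1^{-1}, \dotsc, Z\xi_K^{-1}$ have codimension two, so they lie on a hypersurface $F = 0$ of degree only about $\sqrt{K}$. Since $F$ is independent of $v$, the integer $F(v)$ is unlikely to be zero. It has $O(n\sqrt{K})$ prime factors, and they include every large prime dividing any $\Delta(v\xi_i)$. When $K$ is much larger than $n^2$, a typical sample therefore contributes no \emph{new} large prime. A given large prime rarely occurs twice, so a typical sample contributes no large prime at all.

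Several ingredients are borrowed. The auxiliary polynomial is built as in the Thue--Siegel method, and the degree count is the one used for lines in incidence geometry \cite{Guth}. Greatest common divisors have been bounded by Diophantine approximation in \cite{BCZ}, and interpreted as heights on blow-ups in \cite{Sil}. The use of a short list of dangerous primes goes back to Ekedahl, and is the watch list of \cite{NW1}. Lemmas~\ref{lem:hypersurface} and~\ref{lem:bounded} and Proposition~\ref{prop:modulus} are variants of standard escape arguments; see \cite{Bre,SGV}. The deep inputs are the theorems of Nori \cite{Nor} and of Salehi Golsefidy and Varj\'u \cite{SGV}.

Our constants are not uniform in the dimension. As in \cite{DT,SW}, the large dimension limit is taken after the limit $n \to \infty$, and it would be interesting to let $N$ grow like a power of $n$. We also do not determine how often $\abs{H_1(M_n;\Z)}$ is square-free. That condition lives on a hypersurface, where interpolation saves nothing.

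\section{Notation}

We write $f \lesssim g$ or $f = O(g)$ if $\abs{f} \leq Cg$. The positive constants $c$ and $C$ may vary between occurrences. Unless stated otherwise they depend on $\nu$ and on the fixed polynomials under discussion, but not on $n$ or on any modulus, cutoff or translate.

The letters $p$ and $\ell$ denote primes. We write $\mu$ for the M\"obius function, $\omega(q)$ for the number of primes dividing $q$, and $\rad(q)$ for their product. The indicator of an event $\mathcal{E}$ is $\mathbf{1}(\mathcal{E})$.

We put $d := \dim G$. The set of products of $k$ elements of $\Sigma$ is $\Sigma^k$; the entries of these products and of their inverses are at most $e^{Ck}$ in absolute value. The image of $\Gamma$ modulo $q$ is $\Gamma_q$, and $\varepsilon_n(q)$ is the total variation distance between $\gamma_n \bmod q$ and the uniform distribution on $\Gamma_q$. The latter is the law of $\hg \bmod q$.

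For a polynomial $F$, let $\norm{F}$ be the sum of the absolute values of its coefficients. This norm is submultiplicative. If $V$ is a closed variety of $N \times N$ complex matrices defined over $\Q$, then $I(V) \subseteq R$ is the ideal of all integer polynomials vanishing on $V$. We let $\Q[V] := (R/I(V)) \otimes \Q$, and we let $V(\F_p)$ be the set of common zeros of $I(V)$ modulo $p$. The empty set is considered to have infinite codimension.

\section{The common divisor along the walk} \label{sec:reduction}

\subsection{Statement of the divisibility propositions}

We work in the setting of Theorem~\ref{thm:sieve}. The main point is to exclude all large primes at once.

\begin{proposition} \label{prop:large}
For every $\eta > 0$ we have
\[
  \PP\bigl(p \mid \Delta(\gamma_n) \text{ for some } p > e^{\eta n}\bigr) \lesssim e^{-cn},
\]
where the constants may also depend on $\eta$.
\end{proposition}

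We also need a weak bound for a single modulus, with no restriction on its size.

\begin{proposition} \label{prop:modulus}
There is $0 < \delta \leq 1$ such that for all $v \in \Gamma$ and all $q, n \geq 1$,
\[
  \PP\bigl(q \mid \Delta(v\gamma_n)\bigr) \lesssim q^{-\delta} + e^{-\delta n}.
\]
\end{proposition}

Both are proved in Section~\ref{sec:large}. In this section we collect some tools and then deduce the results of the introduction.

\subsection{Spectral and algebraic tools}

We use two published theorems. Call $q$ \defn{good} if it is square-free and all its prime factors exceed $p_0$, a constant which we will enlarge finitely many times.
\begin{itemize}
\item (Nori \cite[Theorem 5.4]{Nor}.) Let $\widetilde{G}$ be a connected, simply connected, perfect linear algebraic group over $\Q$. A finitely generated Zariski-dense subgroup of $\widetilde{G}(\Q)$ surjects onto $\prod_{p \mid q} \widetilde{G}(\F_p)$ for all good $q$, provided $p_0$ is large enough in terms of the subgroup.
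\item (Salehi Golsefidy and Varj\'u \cite[Theorem 1]{SGV}.) If the identity component of the Zariski closure of $\Gamma$ is perfect, then the Cayley graphs of $\Gamma_q$ with respect to any fixed finite symmetric generating set of $\Gamma$ form an expander family, as $q$ runs over good integers.
\end{itemize}

\begin{lemma} \label{lem:mixing}
There is $0 < \lambda < 1$ such that for all good $q$,
\[
  \abs{\Gamma_q} \geq C^{-\omega(q)} q^d \qquad \text{and} \qquad \varepsilon_n(q) \lesssim q^{N^2} \lambda^n.
\]
If $\Gamma$ expands, the second bound holds for all $q \geq 1$. In any case $\varepsilon_n(q) \to 0$ for each fixed $q$.
\end{lemma}

\begin{proof}
Let $\widetilde{G}$ be the simply connected cover of $G$. The preimage of $\Gamma$ in $\widetilde{G}(\Q)$ is finitely generated and Zariski dense, since its image has finite index in $\Gamma$; see \cite[Section 3]{SGV}. The first bound follows from Nori's theorem, because $\abs{\widetilde{G}(\F_p)} \geq (p-1)^d$ and the covering map has a kernel of bounded order.

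Let $\mathcal{A}$ be the operator of convolution by $\nu$ on functions of mean zero on $\Gamma_q$, and take $k$ from the definition of admissibility. The positive semidefinite operator $(\mathcal{A}^k)^* \mathcal{A}^k$ is convolution by a fixed symmetric measure whose support generates $\Gamma$. Its norm is therefore less than $1$ for every $q$. By Cheeger's inequality, the norm is bounded away from $1$ along any expander family. For such a family, the law of $\gamma_n \bmod q$ is within $O(\lambda^n)$ of uniform in $\ell^2$. Now apply Cauchy--Schwarz and $\abs{\Gamma_q} \leq q^{N^2}$.
\end{proof}

\begin{lemma} \label{lem:noether}
Let $V$ be a non-empty closed variety of matrices defined over $\Q$, of dimension $d'$. There are linear forms $y_1, \dotsc, y_{d'} \in R$, algebraically independent on $V$, such that $\Q[V]$ is a finitely generated module over $\Q[y_1, \dotsc, y_{d'}]$. For all large $p$, the map $y : V(\F_p) \to \F_p^{d'}$ has fibres of size $O(1)$.
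\end{lemma}

\begin{proof}
The first statement is Noether normalization over an infinite field. Each matrix entry then satisfies a monic equation on $V$ with coefficients in $\Q[y_1, \dotsc, y_{d'}]$. If $p$ divides no denominator in these equations, they leave $O(1)$ possibilities for each entry once $y$ is given.
\end{proof}

The ideal $I(Z)$ is finitely generated. By the Nullstellensatz, a non-zero integer multiple of a power of each generator lies in the ideal generated by $I(G)$ and the $f_i$. After enlarging $p_0$, we conclude that for $p > p_0$ and $\gamma \in \Gamma$,
\begin{equation} \label{eq:null}
  p \mid \Delta(\gamma) \quad \Longrightarrow \quad p \mid F(\gamma) \text{ for all } F \in I(Z).
\end{equation}

\begin{lemma} \label{lem:squarefree}
There is $0 < \eta \leq 1/2$ such that $\PP(s \mid \Delta(\gamma_n)) \lesssim s^{-7/4}$ for all square-free $s \leq e^{2\eta n}$.
\end{lemma}

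\begin{proof}
Removing the primes up to $p_0$ changes $s$ by a bounded factor, so we may assume that $s$ is good. By \eqref{eq:null}, the event forces $\gamma_n \bmod p$ to lie in $Z(\F_p)$ for every $p \mid s$. Lemma~\ref{lem:noether} gives $\abs{Z(\F_p)} \leq Cp^{d-2}$. By Lemma~\ref{lem:mixing} the probability is then
\[
  \lesssim C^{\omega(s)} s^{-2} + s^{N^2} \lambda^n.
\]
We have $C^{\omega(s)} \lesssim s^{1/4}$, and the last term is at most $s^{-2}$ if $e^{2\eta(N^2+2)} \lambda \leq 1$.
\end{proof}

We keep this value of $\eta$ for the rest of Section~\ref{sec:reduction}.

\subsection{Tail bounds}

\begin{proof}[Proof of the first assertion of Theorem~\ref{thm:sieve}]
By monotonicity in $T$ we may assume $T \leq e^{\eta n}$. Put $S := T^{\delta/4}$, with $\delta$ from Proposition~\ref{prop:modulus}, and abbreviate $\Delta = \Delta(\gamma_n)$. By Proposition~\ref{prop:large}, outside an event of probability $O(e^{-cn})$ all primes dividing $\Delta$ are at most $e^{\eta n}$. In particular $\Delta$ is finite. Assume this, and suppose $\Delta > T$.

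If $\rad(\Delta) > S$, we multiply its prime factors together one at a time until the product exceeds $S$. This gives a square-free divisor $s$ of $\Delta$ with $S < s \leq e^{2\eta n}$. By Lemma~\ref{lem:squarefree}, such a divisor exists with probability $O(S^{-3/4})$.

If $\rad(\Delta) \leq S$, the same procedure with multiplicities gives a divisor $q$ of $\Delta$ with $T < q \leq TS$ and $\rad(q) \leq S$. Since $q \leq e^n$, Proposition~\ref{prop:modulus} bounds the probability that a given such $q$ divides $\Delta$ by $O(q^{-\delta})$. Finally,
\[
  \sum_{\substack{q > T \\ \rad(q) \leq S}} q^{-\delta}
  \leq T^{-\delta/2} \sum_{s \leq S} \mu(s)^2 \prod_{p \mid s} \frac{1}{p^{\delta/2}-1}
  \lesssim T^{-\delta/2} S = T^{-\delta/4},
\]
because only finitely many primes contribute a factor larger than $1$.
\end{proof}

An event determined modulo a fixed integer has, for $\hg$, the limit of its probabilities for $\gamma_n$. The event $\Delta > T$ is an increasing union of such events. Letting $n \to \infty$, we obtain
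\begin{equation} \label{eq:haar}
  \PP(\Delta(\hg) > T) \lesssim T^{-c} \qquad \text{and} \qquad \PP(s \mid \Delta(\hg)) \lesssim s^{-7/4}
\end{equation}
for all $T \geq 1$ and all square-free $s$. In particular $\Delta(\hg)$ is almost surely finite.

\subsection{Convergence in total variation}

It is convenient to record where $\gamma$ meets $Z$ as well. Define
\[
  \iota(\gamma) := \bigl(\Delta(\gamma),\ \gamma \bmod \Delta(\gamma)\bigr)
\]
if $\Delta(\gamma)$ is finite, and $\iota(\gamma) := \infty$ otherwise. The next proposition contains the second assertion of Theorem~\ref{thm:sieve}.

\begin{proposition} \label{prop:tv}
The distance $\dtv(\iota(\gamma_n), \iota(\hg))$ tends to zero. It is $O(e^{-cn})$ if $\Gamma$ expands.
\end{proposition}

\begin{proof}
Let $1 \leq T \leq S \leq e^{\eta n}$, and let $\gamma$ denote either $\gamma_n$ or $\hg$. Fix $0 < c_0 \leq 1$ such that in both cases $\PP(\Delta(\gamma) > t) \lesssim t^{-c_0}$ for $1 \leq t \leq e^{\eta n}$. For $b \leq T$ and $z \in \Gamma_b$ put
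\[
  \psi_{b,z}(\gamma) := \mathbf{1}(\gamma \equiv z \bmod b) \sum_{s \leq S} \mu(s)\, \mathbf{1}(bs \mid \Delta(\gamma)).
\]
If $\Delta(\gamma) \leq S$, this equals $\mathbf{1}(\iota(\gamma) = (b,z))$ by M\"obius inversion. If $\Delta(\gamma) > S$, that indicator vanishes and $\sum_z \abs{\psi_{b,z}(\gamma)} \leq Y$, where $Y$ counts the square-free $s \leq S$ with $s \mid \Delta(\gamma)$. A square-free $t$ is the least common multiple of $3^{\omega(t)}$ pairs. So Lemma~\ref{lem:squarefree} and \eqref{eq:haar} give
\[
  \E Y^2 \lesssim \sum_{t \leq S^2} \mu(t)^2\, 3^{\omega(t)} t^{-7/4} \lesssim 1.
\]
By Cauchy--Schwarz,
\[
  \sum_{z \in \Gamma_b} \bigl\lvert \PP(\iota(\gamma) = (b,z)) - \E \psi_{b,z}(\gamma) \bigr\rvert \lesssim S^{-c_0/2}.
\]
For fixed $b$ and $s$, the events $\{\gamma \equiv z \bmod b,\ bs \mid \Delta(\gamma)\}$ are disjoint and are determined modulo $bs$. Hence
\[
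  \sum_{z \in \Gamma_b} \bigl\lvert \E \psi_{b,z}(\gamma_n) - \E \psi_{b,z}(\hg) \bigr\rvert \leq 2 \sum_{s \leq S} \varepsilon_n(bs).
\]
Summing over $b \leq T$ and adding the probabilities that $\Delta > T$, we find
\[
  \dtv(\iota(\gamma_n), \iota(\hg)) \lesssim T^{-c_0} + T S^{-c_0/2} + TS \max_{q \leq TS} \varepsilon_n(q).
\]
Take $T = S^{c_0/4}$. In general we let $n \to \infty$ and then $S \to \infty$. If $\Gamma$ expands, we take $S = e^{\eta' n}$ for a small $\eta' > 0$ and use Lemma~\ref{lem:mixing}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cokernel}]
Let the $f_i$ be the minors of $A$ of size $a-j$. By the theory of the Smith normal form, $\Delta(\gamma) = m_1 \cdots m_{a-j}$ is the order of $\coker_j A(\gamma)$. This group is therefore almost surely finite for $\gamma = \hg$. Suppose $\Delta(\gamma) = q$ is finite. The matrix $A(\gamma) \bmod q$ determines all the numbers $\gcd(m_i,q)$, and $\gcd(m_i,q) = m_i$ for $i \leq a-j$. So $\coker_j A(\gamma)$ is a function of $\iota(\gamma)$, and Proposition~\ref{prop:tv} applies.
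\end{proof}

\subsection{The limit laws}

\begin{proof}[Proof of Corollary~\ref{cor:manifolds}]
The mapping class group surjects onto $\Sp_{2g}(\Z)$, so its action on homology gives an admissible walk $\gamma_n$ with $\Gamma = \Sp_{2g}(\Z)$. This group expands, and $\widehat{\Gamma} = \prod_p \Sp_{2g}(\Z_p)$. Let $L \subset \Z^{2g}$ be the Lagrangian of classes which die in the handlebody. By Mayer--Vietoris,
\[
  H_1(M_n;\Z) \cong \Z^{2g}/(L + \gamma_n L).
\]
This is the cokernel of a $g \times g$ block $A(\gamma_n)$ of $\gamma_n$. Over any field, the corank of $A(x)$ is $\dim(L \cap xL)$.

A Lagrangian meeting $L$ in dimension exactly $k$ is specified by a $k$-dimensional subspace of $L$ and a symmetric matrix of size $g-k$. These Lagrangians form a stratum of dimension $k(g-k) + \binom{g-k+1}{2}$, hence of codimension $\binom{k+1}{2}$. The orbit map $x \mapsto xL$ preserves codimension under taking preimages. So the locus of corank at least two has codimension three, and Theorem~\ref{thm:cokernel} applies with $j = 1$. This proves the second assertion.

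Over $\F_p$ there are $\prod_{i=1}^g (p^i+1)$ Lagrangians. The strata $k = 0$ and $k = 1$ contain $p^{g(g+1)/2}$ and $\frac{p^g-1}{p-1}\, p^{g(g-1)/2}$ of them. The reductions of $\hg$ at different primes are independent, so $\PP(\coker_1 A(\hg) = 0)$ equals
\[
  \prod_p \frac{1-p^{-g-1}}{(1-p^{-1}) \prod_{i=1}^g (1+p^{-i})}
  = \prod_p \frac{1-p^{-g-1}}{1-p^{-2}} \prod_{i=2}^g \frac{1-p^{-i}}{1-p^{-2i}}
  = \frac{\zeta(2)}{\zeta(g+1)} \prod_{i=2}^g \frac{\zeta(2i)}{\zeta(i)},
\]
which is the stated constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:submatrix}]
Since $a < N$, the group $\SL_N$ acts transitively on the $a \times N$ matrices of rank $a$, and these form an open set among all $a \times N$ matrices. Hence the locus where the submatrix has rank less than $a$ has codimension at least $u+1$. When $u = 0$, the locus of rank less than $a-1$ has codimension at least $4$. We apply Theorem~\ref{thm:cokernel} with $j = 0$ if $u \geq 1$, and with $j = 1$ if $u = 0$.

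By transitivity over each $\Z_p$, the $a$ chosen rows of $\hg$ form a Haar random $a \times N$ matrix conditioned to have rank $a$ modulo every prime. This condition fails with probability at most $\sum_p \sum_{i > N-a} p^{-i} = O(2^{a-N})$. Up to this error we may replace the submatrix by a Haar random $a \times (a+u)$ matrix $X$ over $\prod_p \Z_p$.

Let $u \geq 1$. We count submodules with quotient $B$, as in \cite{FW}, and multiply by the probability that the columns generate a given one. This gives
\[
  \PP(\coker X \cong B) = \frac{\abs{\Sur(\Z^a,B)}}{\abs{B}^a} \cdot \frac{1}{\abs{B}^u \abs{\Aut B}} \prod_{k=u+1}^{u+a} \zeta(k)^{-1}.
\]
The group $B$ has at most $\abs{B}/(p-1)$ subgroups of index $p$. So the first factor differs from $1$ by at most $\abs{B} \sum_p p^{-a}/(p-1) = O(\abs{B}\, 2^{-a})$, and the probability is $\CL_u(B) + O(2^{-a})$.

Let $u = 0$. Counting matrices of each rank, the probability that $X \bmod p$ has corank at most one is
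\[
  \Bigl(1 + \frac{1}{p^2-p} - \frac{p^{-a}}{p-1}\Bigr) \prod_{i=2}^a (1-p^{-i}).
\]
The product over all $p$ is $\kappa + O(2^{-a})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:band}]
Let $Q_1, \dotsc, Q_n$ be the diagonal blocks, and put
\[
  U(X) = \begin{pmatrix} I & X \\ 0 & I \end{pmatrix}, \qquad
  V(X) = \begin{pmatrix} I & 0 \\ X & I \end{pmatrix}, \qquad
  \tau(Q) = \begin{pmatrix} Q & I \\ -I & 0 \end{pmatrix}.
\]
Arrange the generators of the cokernel in row vectors $z_1, \dotsc, z_n$ of length $m$, where the first $u$ entries of $z_1$ are zero. The relations are $z_{i+1} = z_i Q_i - z_{i-1}$, with $z_0 = z_{n+1} = 0$. Thus $(z_{n+1},z_n) = (z_1,0)\gamma_n$ with $\gamma_n = \tau(Q_1) \cdots \tau(Q_n)$. Eliminating $z_2, \dotsc, z_n$ shows that $\coker A_n$ is the cokernel of an $(m-u) \times m$ submatrix of $\gamma_n$.

It remains to check that the walk is admissible with $\Gamma = \SL_{2m}(\Z)$. Let $\Gamma'$ be generated by the elements $\alpha^{-1}\beta$ with $\alpha,\beta \in \Sigma^2$. We have $\tau(Q)^{-1}\tau(Q') = V(Q'-Q)$, and the differences of the values of $\xi$ generate $\Z$. So $\Gamma'$ contains $V(X)$ for every integer matrix $X$. For a possible block $Q$, it also contains
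\[
  \tau(Q)^{-1} V(X) \tau(Q) = V(-Q)\, U(-X)\, V(Q),
\]
and hence every $U(X)$. These matrices and their commutators include all elementary matrices, so $\Gamma' = \SL_{2m}(\Z)$.
\end{proof}

\section{Large divisors} \label{sec:large}

We now prove Propositions~\ref{prop:large} and~\ref{prop:modulus}. Fix linear forms $y = (y_1, \dotsc, y_d)$ given by Lemma~\ref{lem:noether} for $V = G$.

\subsection{Hypersurfaces}

The auxiliary polynomial will have exponentially large degree, so we keep track of the degree in the following estimate.

\begin{lemma} \label{lem:hypersurface}
There is $\delta_0 > 0$ such that for all $D \geq 1$, all non-zero rational polynomials $P$ in $d$ variables of degree at most $D$, and all $n \geq 0$,
\[
  \PP\bigl(P(y(\gamma_n)) = 0\bigr) \lesssim D e^{-\delta_0 n}.
\]
\end{lemma}

\begin{proof}
Scale $P$ to have coprime integer coefficients, and define $\delta_0$ by $e^{\delta_0(N^2+1)}\lambda = 1$. Choose a prime $\ell$ between $e^{\delta_0 n}$ and $2e^{\delta_0 n}$. We may assume that $n$, and so $\ell$, is large. The polynomial $P$ is non-zero modulo $\ell$, so it has at most $D\ell^{d-1}$ zeros in $\F_\ell^d$. By Lemma~\ref{lem:noether}, the function $P \circ y$ vanishes at $O(D\ell^{d-1})$ points of $\Gamma_\ell \subseteq G(\F_\ell)$. Lemma~\ref{lem:mixing} now bounds the probability by $O(D/\ell + \ell^{N^2}\lambda^n)$.
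\end{proof}

\begin{lemma} \label{lem:bounded}
Fix $D_0$. Uniformly over all $h \in R$ of degree at most $D_0$ which do not vanish identically on $G$, we have $\PP(h(\gamma_n) = 0) \lesssim e^{-\delta_0 n}$.
\end{lemma}

\begin{proof}
Since $G$ is connected, $\Q[G]$ is a domain, and its fraction field is a finite extension of $\Q(y)$. Consider multiplication by $h$ on this extension. As $h$ is integral over the integrally closed ring $\Q[y]$, the characteristic polynomial has coefficients in $\Q[y]$. Its constant term $P_h$ is non-zero. By Cayley--Hamilton, $P_h \circ y$ vanishes at every zero of $h$ in $G$.

In a fixed basis, the matrix of $h$ is a rational linear combination of the matrices of the finitely many monomials of degree at most $D_0$. Clearing a common denominator of those matrices shows that $\deg P_h = O(1)$. Now apply Lemma~\ref{lem:hypersurface}.
\end{proof}

\subsection{A single modulus}

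If $q$ is large compared with the entries of $\xi$, a congruence modulo $q$ for $\xi$ can be replaced by an equation.

\begin{proof}[Proof of Proposition~\ref{prop:modulus}]
Let $f$ be one of the $f_i$ which does not vanish identically on $G$, and fix $\gamma_* \in \Gamma$ with $f(\gamma_*) \neq 0$. The functions on $G$ given by elements of $R$ of degree at most $\deg f$ form a finitely generated torsion-free abelian group. Let $h_1, \dotsc, h_t$ be a basis. For $w \in \Gamma$ we can write
\[
  f(wx) = c_1 h_1(x) + \cdots + c_t h_t(x) \qquad (x \in G)
\]
with integers $c_i$ depending on $w$. Setting $x = w^{-1}\gamma_*$ shows that $\gcd(c_1, \dotsc, c_t)$ divides $f(\gamma_*)$.

For $k \geq 0$ let $\Xi$ be the set of $\xi \in \Sigma^k$ with $q \mid f(w\xi)$. Suppose that the vectors $(h_1(\xi), \dotsc, h_t(\xi))$ with $\xi \in \Xi$ span $\Q^t$. Then some $t$ of them have a non-zero determinant $J$, and $\abs{J} \lesssim e^{Ck}$. Cramer's rule gives $q \mid Jc_i$ for every $i$, so $q \mid Jf(\gamma_*)$. It follows that $q \leq C_1 e^{C_1 k}$, for a constant $C_1 \geq 1$ which does not depend on $w$.

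We may assume $q > C_1$. Let $k$ be the largest integer with $0 \leq k \leq n$ and $C_1 e^{C_1 k} < q$. The vectors above then fail to span, so a non-zero integer combination of the $h_i$ vanishes on $\Xi$. By Lemma~\ref{lem:bounded}, uniformly in $w$,
\[
  \PP\bigl(q \mid f(w\gamma_k)\bigr) \lesssim e^{-\delta_0 k} \lesssim q^{-\delta_0/C_1} + e^{-\delta_0 n}.
\]
To finish, condition on the first $n-k$ steps of the walk and take $w = v\gamma_{n-k}$. We may take $\delta = \min(1,\delta_0/C_1)$.
\end{proof}

\subsection{The auxiliary polynomial}

If $Z$ is empty, Proposition~\ref{prop:large} follows from \eqref{eq:null} with $F = 1$. So assume that $Z$ is non-empty. We first show that vanishing on $Z$ follows from few linear conditions with small coefficients.

\begin{lemma} \label{lem:conditions}
For each integer $D \geq 1$ there is a collection of $O(D^{d-2})$ integer-valued linear forms on $\{F \in R \mid \deg F \leq D\}$ with the following properties. Each is bounded in absolute value by $C^D \norm{F}$, and if all of them vanish at $F$ then $F \in I(Z)$.
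\end{lemma}

\begin{proof}
Let $d' = \dim Z \leq d-2$. By Lemma~\ref{lem:noether}, $\Q[Z]$ is generated as a module over a polynomial ring $\Q[z_1, \dotsc, z_{d'}]$ by finitely many elements $w_1 = 1, w_2, \dotsc, w_t$. For each matrix entry $x_\alpha$, choose a $t \times t$ matrix $X_\alpha$ over $\Q[z]$ such that
\[
  x_\alpha w_i = \sum_{l} (X_\alpha)_{il}\, w_l \qquad \text{in } \Q[Z].
\]
Let $b \geq 1$ be a common denominator for the coefficients of these matrices. Write each monomial as $x_{\alpha_1} \cdots x_{\alpha_s}$, with its factors in some fixed order. By induction on $s$,
\[
  x_{\alpha_1} \cdots x_{\alpha_s} = \sum_l (X_{\alpha_1} \cdots X_{\alpha_s})_{1l}\, w_l \qquad \text{in } \Q[Z].
\]
For $s \leq D$, the entries of $b^D X_{\alpha_1} \cdots X_{\alpha_s}$ are integer polynomials in $z$ of degree at most $CD$ and norm at most $C^D$. Assign to the monomial the list of all coefficients in the first row of this matrix, and extend linearly. This defines at most $t(CD+1)^{d'}$ linear forms of the required size. If they all vanish at $F$, then $b^D F = 0$ in $\Q[Z]$.
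\end{proof}

We recall Siegel's lemma \cite[Lemma 2.9.1]{BG}. Consider a homogeneous linear system with $U$ unknowns, at most $U/2$ equations, and integer coefficients bounded by $H \geq 1$. Then it has a non-zero integer solution with entries bounded by $UH$.

\begin{proposition} \label{prop:auxiliary}
Let $K, k \geq 1$ and $\xi_1, \dotsc, \xi_K \in \Sigma^k$. There is a non-zero integer polynomial $P$ in $d$ variables with
\[
  \deg P \leq C\sqrt{K} \qquad \text{and} \qquad \norm{P} \leq e^{Ck\sqrt{K}}
\]
which has the following property. If $v \in \Gamma$, $p > p_0$, and $p \mid \Delta(v\xi_i)$ for some $i$, then $p \mid P(y(v))$.
\end{proposition}

\begin{proof}
We look for $P$ of degree at most $D$ such that each of the polynomials
\[
  F_i(x) := P\bigl(y(x\xi_i^{-1})\bigr), \qquad 1 \leq i \leq K,
\]
lies in $I(Z)$. These have degree at most $D$. By Lemma~\ref{lem:conditions} it is enough to solve at most $C_2 K D^{d-2}$ homogeneous linear equations in the coefficients of $P$, for a constant $C_2 \geq 1$. The number of unknowns is $\binom{D+d}{d} \geq D^d/d!$. If we take
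\[
  D := \bigl\lceil (2\, d!\, C_2 K)^{1/2} \bigr\rceil,
\]
then there are at least twice as many unknowns as equations.

Each coordinate of $y(x\xi_i^{-1})$ is a linear form in $x$ of norm at most $e^{Ck}$. A product of at most $D$ of them has norm at most $e^{CkD}$. The coefficients of our equations are therefore integers of size at most $e^{CkD}$. There are at most $(D+1)^d \leq e^{CD}$ unknowns, so Siegel's lemma gives a non-zero solution with $\norm{P} \leq e^{CkD}$.

Finally, if $p \mid \Delta(v\xi_i)$ then \eqref{eq:null} shows that $p$ divides $F_i(v\xi_i) = P(y(v))$.
\end{proof}

\subsection{The list of large primes}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
We may assume that $n \geq 2$ and $e^{\eta n} > p_0$. Put
\[
  k := \lfloor n/2 \rfloor, \qquad \beta := \delta \min(\eta, 1/2), \qquad K := \lceil e^{\beta n} \rceil,
\]
where $\delta \leq \delta_0$ comes from Proposition~\ref{prop:modulus}. Let $v$ be a copy of $\gamma_{n-k}$ and let $\xi_1, \dotsc, \xi_K$ be copies of $\gamma_k$, all independent. Then each $v\xi_i$ has the law of $\gamma_n$. Define
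\[
  \mathcal{P}_i := \{p > e^{\eta n} : p \mid \Delta(v\xi_i)\}, \qquad \mathcal{L}_i := \mathcal{P}_1 \cup \cdots \cup \mathcal{P}_i, \qquad \mathcal{L}_0 := \emptyset.
\]
We must bound $\theta := \PP(\mathcal{P}_i \neq \emptyset)$, which does not depend on $i$.

First we show that the final list $\mathcal{L}_K$ is short. Choose $P$ by Proposition~\ref{prop:auxiliary}, as a function of $\xi_1, \dotsc, \xi_K$ alone. It is then independent of $v$, and Lemma~\ref{lem:hypersurface} gives
\[
  \PP\bigl(P(y(v)) = 0\bigr) \lesssim \sqrt{K}\, e^{-\delta_0 n/2}.
\]
Every prime of $\mathcal{L}_K$ divides the integer $P(y(v))$, whose absolute value is at most $e^{Cn\sqrt{K}}$. So there is a deterministic number $W \lesssim n\sqrt{K}$ such that
\begin{equation} \label{eq:short}
  \PP(\abs{\mathcal{L}_K} > W) \lesssim \sqrt{K}\, e^{-\beta n}.
\end{equation}

Next we show that primes rarely recur. Condition on $v$ and $\xi_1, \dotsc, \xi_{i-1}$, which determine $\mathcal{L}_{i-1}$. By Proposition~\ref{prop:modulus}, each $p \in \mathcal{L}_{i-1}$ lies in $\mathcal{P}_i$ with conditional probability $O(p^{-\delta} + e^{-\delta k}) = O(e^{-\beta n})$. Hence
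\begin{equation} \label{eq:recur}
  \PP\bigl(\abs{\mathcal{L}_{i-1}} \leq W \text{ and } \mathcal{P}_i \cap \mathcal{L}_{i-1} \neq \emptyset\bigr) \lesssim W e^{-\beta n}.
\end{equation}

If $\mathcal{P}_i$ is non-empty, then either it meets $\mathcal{L}_{i-1}$ or the list grows at step $i$. When $\abs{\mathcal{L}_K} \leq W$, the list grows at most $W$ times. In all cases, therefore,
\[
  \sum_{i=1}^K \mathbf{1}(\mathcal{P}_i \neq \emptyset)
  \leq K\, \mathbf{1}(\abs{\mathcal{L}_K} > W) + W + \sum_{i=1}^K \mathbf{1}\bigl(\abs{\mathcal{L}_{i-1}} \leq W \text{ and } \mathcal{P}_i \cap \mathcal{L}_{i-1} \neq \emptyset\bigr).
\]
Take expectations, divide by $K$, and use \eqref{eq:short} and \eqref{eq:recur}. We obtain
\[
  \theta \lesssim \sqrt{K}\, e^{-\beta n} + \frac{n}{\sqrt{K}} + n\sqrt{K}\, e^{-\beta n} \lesssim n e^{-\beta n/2},
\]
which proves the proposition.
\end{proof}

\end{document}
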